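\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\covgen}{\operatorname{cov.gen}}
\newcommand{\rat}{\dashrightarrow}
\newcommand{\FT}{\mathrm{FT}^{\mathrm{t}}}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

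\title[Genus of self-maps and limits of bounded families]{The genus of birational self-maps in every dimension, and limits of birationally bounded families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A hypersurface contracted by a birational self-map of a smooth projective variety $X$ is birational to a product $\p^1\times S$. We show, in every dimension, that the covering genus of $S$ is unbounded exactly when $X$ is birational to a conic bundle, or to a del Pezzo fibration of degree $d\ge 3$ with a multisection of degree less than $d$. We also show that birational boundedness specialises in smooth projective families. In particular, the smooth limits of Fano manifolds of a given dimension are birationally bounded.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We work over $\C$. Let $X$ be a smooth projective variety of dimension $n\ge 3$, and let $E\subset X$ be an irreducible hypersurface contracted by $\varphi\in\Bir(X)$. Then $E$ is birational to $\p^1\times S$, where $\dim S=n-2$. The \emph{covering genus} $\covgen(S)$ is the least integer $g$ such that $S$ is covered by curves of geometric genus $\le g$. It depends only on $E$: either $S$ is uniruled and $\covgen(S)=0$, or $S$ is the base of the maximal rationally connected (MRC) fibration of $E$. We call the largest of these numbers, for the hypersurfaces contracted by $\varphi$, the \emph{genus} of $\varphi$.

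For threefolds this is the genus of Frumkin and Lamy \cite{Frumkin,Lamy}. Blanc, Cheltsov, Duncan and Prokhorov \cite[Theorem~1.1]{BCDP} proved that it is unbounded on $\Bir(X)$ precisely for the threefolds birational to conic bundles or to cubic surface fibrations. In higher dimension they treated two extreme cases, trivial conic bundles and solid Fano varieties. Contracted hypersurfaces of unbounded birational type have since been found on other conic bundles \cite{BLZ,Floris} and on Severi--Brauer surface fibrations \cite{BSY}; see also \cite{LS}.

Our first result gives the classification in every dimension. A \emph{conic bundle}, or a \emph{del Pezzo fibration of degree $d$}, is a morphism whose generic fibre is a smooth conic, or a smooth del Pezzo surface of degree $d$. A \emph{multisection of degree $r$} is a closed point of degree $r$ of the generic fibre.

\begin{theorem}\label{Main}
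Let $X$ be a smooth projective variety of dimension $n\ge 3$.
\begin{enumerate}
\item\label{Main1} The genus is unbounded on $\Bir(X)$ when $X$ is birational to a conic bundle.
\item\label{Main2} The genus is unbounded on $\Bir(X)$ when $X$ is birational to a del Pezzo fibration of degree $d\ge 3$ that has a multisection of degree $<d$.
\item\label{Main3} In all other cases, the genus is bounded on $\Bir(X)$.
\end{enumerate}
\end{theorem}

Over a curve there is always a section, so the condition on multisections is invisible for $n=3$. It cannot be dropped for $n=4$ (Example~\ref{Ex:cubic}). The theorem also shows that fibrations into Fano varieties of dimension $\ge 3$ give no further cases.

Part \eqref{Main3} rests on the boundedness of Fano varieties, and on following bounded varieties into degenerate fibres. Our second result concerns the same question when the polarisation is lost in the limit, but the limit is smooth.

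A set $\cB$ of $n$-dimensional varieties is \emph{$m$-bounded} if there is a projective morphism $\cV\to T$, with $T$ of finite type and $\dim T\le m$, such that each member of $\cB$ is birational to a component of a fibre. It is \emph{birationally bounded} if it is $m$-bounded for some $m$. Equivalently, its members are birational to hypersurfaces of bounded degree. A \emph{limit of $\cB$} is any fibre of a smooth projective family over a smooth connected curve in which uncountably many fibres are birational to members of $\cB$. We say that $\cB$ is \emph{closed} if each of its limits is birational to one of its members.

\begin{theorem}\label{MainSpec}
The limits of a birationally bounded set form a birationally bounded set. More precisely, let $\cB$ be the set of fibres of a projective family of $n$-dimensional varieties over a base of dimension $\le m$. Then there is an $(m-1)$-bounded set $\cC$ such that $\cB\cup\cC$ is closed.
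\end{theorem}

For $m=0$ the set $\cC$ is empty, and the statement is due to Kontsevich and Tschinkel \cite{KT}; it contains the specialisation of rationality. For $m>0$ new birational types can appear in the limit, and the theorem bounds them. Together with \cite{Birkar}, it gives the following.

\begin{corollary}\label{Cor:Fano}
For each $n$ there is an integer $e$ with the following property. If the very general fibre of a smooth projective family of $n$-folds over a smooth connected curve is birational to a terminal Fano variety, then every fibre is birational to a hypersurface of degree $\le e$.
\end{corollary}

Such limits are not bounded up to isomorphism, as $\p^1\times\p^1$ specialises to every $\mathbb F_{2k}$. Some hypothesis on singularities is needed, as $\p^2$ degenerates to cones over plane curves of any degree. For singular fibres of Fano fibrations, bounds on measures of irrationality were obtained by Birkar and Loginov \cite{BL} and by Birkar and Qu \cite{BQ}.

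Our bounds are not effective, and we leave the following finer problems open.

\begin{question}
For which $X$ of dimension $\ge 4$ do the hypersurfaces contracted by $\Bir(X)$ form a birationally bounded set?
\end{question}

\begin{question}
Is every smooth limit of Fano manifolds birational to a Fano variety?
\end{question}

Here is an outline of the proofs. For Theorem~\ref{Main}\eqref{Main3}, we decompose a self-map into Sarkisov links, as in \cite{BCDP}. The difficulty lies in the divisors that do not dominate the base of the link contracting them. We follow such a divisor backwards along the decomposition. Either it stays vertical all the way to $X$, or it is swept out by fibres of a bounded Fano fibration (Section~\ref{Sec:Bound}). For Theorem~\ref{Main}\eqref{Main2}, Bertini involutions are not always available. We move the multisection along an anticanonical curve and use translations of genus one pencils, which treats all degrees at once (Section~\ref{Sec:DP}). For Theorem~\ref{MainSpec}, we make the universal family toroidal once and for all, and show that the strata of its pull-backs to curves are bounded. Each limit is read off from these strata by the formula of \cite{KT} (Section~\ref{Sec:Spec}).

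\section{Conic bundles}\label{Sec:Conic}

We say that a collection of subvarieties \emph{covers} a variety if its union lies in no countable union of proper closed subsets. The Hilbert scheme has countably many components, so curves of genus $\le g$ that cover a variety in this sense include a dense subset of an algebraic covering family of curves of genus $\le g$.

\begin{remark}\label{Rem:Model}
Let $X$ and $X'$ be birational normal projective varieties. Only finitely many divisorial valuations are divisors on exactly one of them. If $E\subset X$ is contracted by $\varphi$, and neither of the valuations $E$, $\varphi(E)$ is in this finite set, then $E$ is also a divisor on $X'$ contracted by $\varphi$. So the birational types of contracted hypersurfaces are the same on $X$ and $X'$, with finitely many exceptions. In the proof of Theorem~\ref{Main} we may therefore change the model freely.
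\end{remark}

\begin{lemma}\label{Lem:Lower}
Let $S$ be smooth and projective, and let $A$ be the pull-back of a very ample divisor under a generically finite morphism. If $k\ge 0$ and $K_S-kA$ is linearly equivalent to an effective divisor, then $2\covgen(S)-2\ge k$.
\end{lemma}

\begin{proof}
Let $C\to S$ be the normalisation of a general member of a covering family of curves. Its normal sheaf is generically generated by global sections, so $2g(C)-2\ge K_S\cdot C\ge kA\cdot C\ge k$.
\end{proof}

The next proof uses the involutions of \cite[Section~2]{BCDP}. Subvarieties mapping birationally into the base are used in the same way in \cite{BLZ,Floris}.

\begin{proposition}\label{Prop:Conic}
If $\pi\colon X\to B$ is a conic bundle with $\dim B\ge 2$, the genus is unbounded on $\Bir(X/B)$.
\end{proposition}

\begin{proof}
We may take $X$ and $B$ smooth and projective. Let $G$ be a resolution of a hypersurface of $X$ dominating $B$. Let $A$ be very ample on $G$, and let $S\in|kA|$ be general. By adjunction and Lemma~\ref{Lem:Lower}, $\covgen(S)$ tends to infinity with $k$.

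A general member of $|kA|$ through a general point of $G$ avoids the other points of the same fibre of $G\to B$. Hence $S$ maps birationally onto a hypersurface $D\subset B$. Over the generic point of $D$, the fibre of $\pi$ is a smooth conic with a rational point $\bar s$.

Write the conic over $\mathcal O_{B,D}$ as $q=0$, and let $b$ be the polar form of $q$. Lift $\bar s$ to $s\in\mathcal O_{B,D}^3$ with $q(s)\ne 0$. The map
\[x\mapsto q(s)\,x-b(x,s)\,s\]
is an involution of the generic conic. Over $D$ it reduces to the constant map to $\bar s$. It thus contracts a hypersurface birational to $\p^1\times S$.
\end{proof}

\section{Sarkisov links and their general fibres}\label{Sec:Links}

A \emph{Mori fibre space} $X/B$ is a contraction of relative Picard rank $1$ with $\dim B<\dim X$, where $X$ is projective, $\QQ$-factorial and terminal, and $-K_X$ is relatively ample. A \emph{Sarkisov link} $\chi$ from $X_1/B_1$ to $X_2/B_2$ has a \emph{base} $Z$, with contractions $B_i\to Z$. It is induced by a pseudo-isomorphism $Y_1\rat Y_2$ over $Z$. For each $i$, one of the following holds:
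\begin{itemize}
\item $Y_i\to X_i$ is a divisorial contraction and $B_i=Z$;
\item $Y_i=X_i$ and $B_i\to Z$ has relative Picard rank $1$.
\end{itemize}

\begin{theorem}[{\cite{HM}, \cite[Theorem~4.28 and Lemma~3.5]{BLZ}}]\label{Thm:Sarkisov}
A birational map between Mori fibre spaces is a composition of Sarkisov links and isomorphisms of Mori fibre spaces. For each link and for general $z\in Z$, the fibres $Y_{1,z}$ and $Y_{2,z}$ are pseudo-isomorphic to a terminal Fano variety $\bar Y_z$.
\end{theorem}

We need two boundedness results. As in \cite[Appendix~A]{BCDP}, a $\QQ$-factorial projective variety $V$ is $\FT$ if there is a terminal pair $(V,\Theta)$ with $-(K_V+\Theta)$ ample. A small $\QQ$-factorialisation of a terminal Fano variety is $\FT$.

\begin{theorem}\label{Thm:BAB}
Fix $n\ge 1$.
\begin{enumerate}
\item\label{BAB1} \textup{\cite{Birkar}} There are integers $m,c$ such that, for every terminal Fano variety $V$ of dimension $\le n$, the divisor $-mK_V$ is very ample and $(-K_V)^{\dim V}\le c$.
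\item\label{BAB2} \textup{\cite[Lemmas~A.6, A.9 and Proposition~A.12]{BCDP}} The property $\FT$ is preserved by pseudo-isomorphisms and by divisorial Mori contractions. The exceptional divisors of such contractions of $\FT$ varieties of dimension $\le n$ form a bounded family.
\end{enumerate}
\end{theorem}

\begin{definition}
A variety is \emph{$(k,e)$-covered} if it is covered by irreducible subvarieties of dimension $\ge k$, each birational to a projective variety of degree $\le e$.
\end{definition}

This is a birational property.

\begin{lemma}\label{Lem:Covered}
If $\p^1\times S$ is $(2,e)$-covered, then $\covgen(S)\le e^2$.
\end{lemma}

\begin{proof}
Each of the covering subvarieties has an image of positive dimension in $S$. The general linear curve sections of its model of degree $\le e$ have genus $\le e^2$, and are not contracted by the map to $S$. Their images cover $S$.
\end{proof}

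A prime divisor of $X$ is \emph{vertical} for $X/B$ if it does not dominate $B$.

\begin{lemma}\label{Lem:Link}
There is an integer $e_n$ with the following property. Let $\chi$ be a link from $X_1/B_1$ to $X_2/B_2$ of dimension $n$, with base $Z$, and let $E\subset X_1$ be a prime divisor that dominates $Z$.
\begin{enumerate}
\item\label{Link1} If $\chi$ contracts $E$, then $E$ is $(n-\dim Z-1,e_n)$-covered.
\item\label{Link2} If $E$ is vertical for $X_1/B_1$, then $E$ is $(n-\dim B_1,e_n)$-covered.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z\in Z$ be general.

\eqref{Link1} Here $E$ is the exceptional divisor of $Y_2\to X_2$. A small $\QQ$-factorialisation of $Y_{2,z}$ is $\FT$, by Theorems~\ref{Thm:Sarkisov} and~\ref{Thm:BAB}\eqref{BAB2}. Run its minimal model program over $X_{2,z}$ \cite{BCHM}. As $X_{2,z}$ is terminal, every component of $E_z$ is contracted at some step. By Theorem~\ref{Thm:BAB}\eqref{BAB2}, these components are birationally bounded. They cover $E$ as $z$ varies.

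\eqref{Link2} Here $B_1\ne Z$, so $X_1=Y_1$. With $m$ and $c$ as in Theorem~\ref{Thm:BAB}\eqref{BAB1}, the system $|-mK_{X_{1,z}}|$ defines the pseudo-isomorphism $\psi\colon X_{1,z}\rat\bar Y_z\subset\p^N$. Put $r=n-\dim B_1$. A general fibre $F$ of $\pi\colon X_1\to B_1$ over $z$ is a terminal Fano variety of dimension $r$, so
\[\deg\psi(F)\le(-mK_F)^r\le m^nc.\]

Let $x$ be a general point of $E_z$, so that $\psi$ is an isomorphism near $x$. Take general fibres $F$ through points tending to $x$. A limit of the cycles $\psi(F)$ has a component $V$ through $\psi(x)$, of dimension $r$ and degree $\le m^nc$. Near $x$, the variety $\psi^{-1}(V)$ lies in the fibre $\pi^{-1}(\pi(x))$. Since $E$ is a component of the proper closed subset $\pi^{-1}(\pi(E))$ and $x$ is general, it lies in $E$. These subvarieties cover $E$.
\end{proof}

\section{Upper bounds for the genus}\label{Sec:Bound}

\begin{proposition}\label{Prop:Back}
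Let $X/B$ be a Mori fibre space of dimension $n$. Let $r$ be the least relative dimension of a Mori fibre space birational to $X$. There is an integer $e$ such that every prime divisor $E\subset X$ contracted by an element of $\Bir(X)$ satisfies one of the following:
\begin{enumerate}
\item\label{Back1} $E$ is $(r,e)$-covered;
\item\label{Back2} $E$ is contracted by a Sarkisov link between models of $X$ whose base $Z$ has dimension $n-r$, and $E$ dominates $Z$.
\end{enumerate}
If $B$ is a point, one can take $e=e_n$.
\end{proposition}

\begin{proof}
Fix a projective embedding of $X$. By the limit argument of Lemma~\ref{Lem:Link}\eqref{Link2}, all vertical divisors of $X/B$ are $(r,e')$-covered, where $e'$ is the degree of a general fibre. Put $e=\max(e',e_n)$, or $e=e_n$ if $B$ is a point.

Decompose the self-map into links $\chi_i$ from $X_{i-1}/B_{i-1}$ to $X_i/B_i$, with bases $Z_i$ and with $X_0/B_0=X/B$. We absorb the isomorphisms into the links. Note that $\dim Z_i\le\dim B_i\le n-r$. Let $\chi_k$ be the first link that contracts $E$, so that $E$ is a divisor on $X_0,\dots,X_{k-1}$.

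Suppose that $E$ dominates $Z_k$. If $\dim Z_k=n-r$ we get \eqref{Back2}. Otherwise Lemma~\ref{Lem:Link}\eqref{Link1} gives \eqref{Back1}.

Suppose now that $E$ does not dominate $Z_k$. Then it is vertical for $X_{k-1}/B_{k-1}$. Let $j\le k-1$ be the least index such that $E$ is vertical for $X_j/B_j$. If $j=0$, then \eqref{Back1} holds by the choice of $e$. If $j>0$, then $E$ dominates $B_{j-1}$, hence also $Z_j$. Lemma~\ref{Lem:Link}\eqref{Link2}, applied to $\chi_j^{-1}$, gives \eqref{Back1}.
\end{proof}

We can now prove the boundedness part of Theorem~\ref{Main}.

\begin{proposition}\label{Prop:Bounded}
Let $X$ be a smooth projective variety of dimension $n\ge 3$ that is not birational to a conic bundle. There is an integer $g$ with the following property. Suppose that a hypersurface contracted by an element of $\Bir(X)$ is birational to $\p^1\times S$, with $\covgen(S)>g$. Then $X$ is birational to a del Pezzo fibration of some degree $d\ge 3$, and $S$ is birational to a multisection of this fibration whose degree lies between $2$ and $d-1$.
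\end{proposition}

\begin{proof}
Assume first that $X$ is not uniruled, so that $K_X$ is pseudo-effective \cite{BDPP}. Let $\varphi=q\circ p^{-1}$ contract $E$, where $p,q\colon W\to X$ are birational morphisms and $W$ is smooth. The strict transform of $E$ is $q$-exceptional with positive discrepancy, so it occurs in the negative part $N_\sigma(K_W)$. Hence $E$ occurs in $p_*N_\sigma(K_W)=N_\sigma(K_X)$, which has finitely many components \cite[Chapter~III]{Nakayama}. The genus is then bounded.

Assume now that $X$ is uniruled. By \cite{BCHM} and Remark~\ref{Rem:Model}, we may replace $X$ with a Mori fibre space and apply Proposition~\ref{Prop:Back}. By hypothesis $r\ge 2$. In case \eqref{Back1}, Lemma~\ref{Lem:Covered} bounds $\covgen(S)$. It also does so in case \eqref{Back2} when $r\ge 3$, by Lemma~\ref{Lem:Link}\eqref{Link1}.

There remains case \eqref{Back2} with $\dim Z=n-2$. In the notation of Section~\ref{Sec:Links}, $E$ is the exceptional divisor of $Y_2\to X_2$, and $X_2/Z$ is a del Pezzo fibration, of degree $d$ say. Pseudo-isomorphic normal projective surfaces are isomorphic, so the generic fibre of $Y_2/Z$ is also a del Pezzo surface. It is the blow-up of the generic fibre of $X_2/Z$ at a closed point, of degree $s<d$. So $E$ is birational to the product of $\p^1$ with this multisection.

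If $s\ge 2$, then $d\ge 3$ and we get the stated conclusion. If $s=1$, then $\covgen(S)=\covgen(Z)$. This number is $0$ when $Z$ is uniruled. Otherwise $Z$ is the base of the MRC fibration of $X$, and the number depends only on $X$.
\end{proof}

\section{Del Pezzo fibrations with a multisection of small degree}\label{Sec:DP}

In this section $B$ is a smooth projective variety of positive dimension, $K=\C(B)$, and $F$ is a del Pezzo surface of degree $d$ over $K$. A closed point of $F$ is \emph{in general position} if its blow-up is a del Pezzo surface. Its degree is then less than $d$.

The self-maps we use are translations along pencils of genus one curves, the classical Halphen twists.

\begin{lemma}\label{Lem:Twist}
Let $p\in F$ be a closed point in general position. Some element of $\Bir_K(F)$ contracts a curve birational to $\p^1_{K(p)}$.
\end{lemma}

\begin{proof}
Let $r=\deg p$, and let $F'\to F$ be the blow-up of $p$. It has degree $d'=d-r\ge 1$, and $\dim|-K_{F'}|=d'$.

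Over $\bar K$, each component $C$ of a non-integral member of $|-K_{F'}|$ is a smooth rational curve, and $\dim|C|=-K_{F'}\cdot C-1$. There are at least two components, counted with multiplicity, so such members form a subset of dimension $\le d'-2$. A general pencil in $|-K_{F'}|$ defined over $K$ thus has only geometrically integral members. Its base scheme $q$ is reduced of degree $d'$, and is disjoint from the exceptional curve.

Blowing up $q$ gives a smooth surface $W$ with a genus one fibration $W\to\p^1_K$, all of whose geometric fibres are integral. Let $E_p,E_q\subset W$ be the exceptional divisors over $p$ and $q$. Their geometric components are disjoint sections. The divisor
\[\alpha=d'E_p-rE_q\]
has degree $0$ on the generic fibre, so it defines a rational point of the Jacobian of this fibre. If this point were torsion, a multiple of $\alpha$ would be linearly equivalent to a combination of fibres. This is impossible, as $\alpha^2<0$.

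Translation by $\alpha$ therefore has infinite order. The fibration is relatively minimal, so the translation is a $K$-automorphism $\tau$ of $W$. Every geometric section has an infinite orbit under $\tau$. For large $k$, the curve $\tau^{-k}(E_p)$ is thus not exceptional over $F$. The self-map of $F$ induced by $\tau^k$ contracts its image onto $p$.
\end{proof}

\begin{lemma}\label{Lem:Position}
If $d\ge 3$ and $F$ has a closed point of degree $<d$, then it has a closed point in general position of degree $\ge 2$.
\end{lemma}

\begin{proof}
There is an extension $L/K$ of degree $r$, with $2\le r<d$ and $F(L)\ne\emptyset$: take the residue field of the given point, or any quadratic extension if the point is rational. In characteristic $0$, a del Pezzo surface of degree $\ge 3$ with a rational point is unirational (\cite[Theorems~29.4 and~30.1]{Manin}, \cite{Kollar}). So the Weil restriction $R_{L/K}(F_L)$ is unirational over $K$, and its $K$-points are dense.

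Over $\bar K$, this restriction is $F^r$. As $r<d$, the tuples of distinct points whose blow-up is del Pezzo form a dense open subset. A $K$-point of this subset is the required closed point.
\end{proof}

\begin{lemma}\label{Lem:Move}
Suppose that $F$ has a closed point $p$ in general position of degree $\ge 2$. Then it has closed points in general position whose residue fields are the function fields of varieties of arbitrarily large covering genus.
\end{lemma}

\begin{proof}
A general anticanonical curve on the blow-up of $p$ maps isomorphically onto a smooth genus one curve $\Gamma\subset F$ through $p$. Since $\deg p\ge 2$, the system $|p|$ on $\Gamma$ has no base points. So there is a morphism $h\colon\Gamma\to\p^1_K$ having $p$ as a fibre. By openness of ampleness, for all but finitely many $t\in\p^1(K)$, the fibre $h^{-1}(t)$ is reduced and its blow-up in $F$ is del Pezzo.

Let $G$ be a smooth projective complex variety with function field $K(\Gamma)$, on which $h$ gives a generically finite morphism $G\to B\times\p^1$. Let $A$ be the pull-back to $G$ of a very ample divisor on $B$, and let $H$ be the pull-back of a point of $\p^1$. The divisor $K_G$ is trivial on the generic fibre $\Gamma$ of $G\to B$. Hence $K_G+k_0A$ is linearly equivalent to an effective divisor for some $k_0$.

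For $k>\max(k_0,0)$, take a general divisor on $B\times\p^1$ whose pull-back $S$ lies in $|kA+H|$. This divisor is the graph of a rational function $t$ on $B$, which avoids the finitely many excluded values. By Bertini's theorem $S$ is smooth and irreducible, as $\dim G\ge 2$. So $h^{-1}(t)$ is a closed point of $F$ in general position, with residue field $\C(S)$. By adjunction,
\[K_S-(k-k_0)A|_S\sim(K_G+k_0A+H)|_S,\]
and the right-hand side is effective. Since $S\to B$ is generically finite, Lemma~\ref{Lem:Lower} gives $2\covgen(S)-2\ge k-k_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Proposition~\ref{Prop:Conic} gives \eqref{Main1}, and Proposition~\ref{Prop:Bounded} gives \eqref{Main3}. For \eqref{Main2}, apply Lemmas~\ref{Lem:Position} and~\ref{Lem:Move} to the generic fibre. We get closed points in general position, with residue fields $\C(S)$ and with $\covgen(S)$ arbitrarily large. For each of them, Lemma~\ref{Lem:Twist} gives a fibrewise self-map that contracts a hypersurface birational to $\p^1\times S$.
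\end{proof}

\begin{example}\label{Ex:cubic}
Let $B$ be an abelian surface, and let $s,t\in\C(B)$ be local coordinates at a point. Let $X\to B$ have generic fibre
\[F\colon\quad x_0^3+sx_1^3+s^2x_2^3+tx_3^3=0.\]
For the rank two valuation defined by $(s,t)$, the four coefficients have distinct values modulo $3$. So $F$ has no point of degree $\le 2$. It has Picard rank $1$ by Segre's criterion \cite{Manin}. By \cite[Theorem~2.6]{Isk}, no Sarkisov link starts from $F$. Hence $F$ is not birational to a conic bundle, nor to another del Pezzo surface of degree $\ge 3$.

As $B$ contains no rational curves, every conic bundle or del Pezzo fibration birational to $X$ is defined over $B$. The genus is therefore bounded on $\Bir(X)$, although the fourfold $X$ is a cubic surface fibration.
\end{example}

\section{Limits of birationally bounded families}\label{Sec:Spec}

We use the specialisation map of Kontsevich and Tschinkel, which refines that of Nicaise and Shinder \cite{NS}.

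\begin{theorem}[{\cite[Section~3]{KT}}]\label{Thm:KT}
Let $Y$ be a smooth variety, projective and dominant over a smooth pointed curve $(C,0)$. Suppose that the fibre over $0$ has simple normal crossing support $\bigcup_{i\in I}D_i$, and put $D_J=\bigcap_{i\in J}D_i$. In the free abelian group on birational classes, the element
\[\sum_{\emptyset\ne J\subseteq I}(-1)^{|J|-1}\,[D_J\times\p^{|J|-1}]\]
depends only on the birational class of the generic fibre over $\C(C)$. Here the class of a disconnected variety is the sum of the classes of its components.
\end{theorem}

Toroidal models were used to study degenerations of Fano varieties in \cite{BQ}. We take one such model for the whole universal family. The point is that, for an equidimensional model, the strata stay bounded however tangent the curve is to the boundary of the base.

\begin{theorem}[{\cite[Theorem~2.1 and Proposition~4.4]{AK}}]\label{Thm:AK}
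A surjective morphism of projective varieties with geometrically integral generic fibre has a projective birational model $\cY\to\bar T$ that is toroidal and equidimensional. Moreover $\bar T$ is smooth, and both toroidal embeddings are without self-intersection.
\end{theorem}

\begin{lemma}\label{Lem:Strata}
Let $\cY\to\bar T$ be as in Theorem~\ref{Thm:AK}. Let $T$ be a dense open subset of the open stratum of $\bar T$ over which the fibres are integral. There is an integer $N$ with the following property.

Let $\gamma\colon(C,0)\to(\bar T,t)$ be a morphism from a smooth curve, with $\gamma(C\setminus\{0\})\subseteq T$. Then the generic fibre of $\cY\times_{\bar T}C\to C$ is birational to that of some $Y\to C$ as in Theorem~\ref{Thm:KT}, in which each component of each $D_J$ is birational to some $W\times\p^k$. Here $W$ is an \'etale cover of degree $\le N$ of a component of $\Sigma\cap\cY_t$, for a stratum $\Sigma$ of $\cY$.
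\end{lemma}

\begin{proof}
Let $Y'$ be the normalisation of the component of $\cY\times_{\bar T}C$ that dominates $C$. Its boundary is the union of the fibre over $0$ and the preimage of the boundary of $\cY$. We describe $Y'$ above a point $y\in\cY_t$, lying in a stratum $\Sigma$.

Near $y$, the variety $\cY$ is analytically isomorphic to $\Spec\C[Q]\times\C^l$. Here $Q$ is the monoid of effective Cartier divisors supported on the boundary, and $\Sigma=\{o\}\times\C^l$, where $o$ is the torus-fixed point. Choose local coordinates $t_1,\dots,t_m$ on $\bar T$ such that the boundary is $t_1\cdots t_s=0$. For $j\le s$, let $p_j\in Q$ be the divisor of $t_j$. By equidimensionality, cones map onto cones \cite[Lemma~4.1]{AK}, so $p_1,\dots,p_s$ are linearly independent in $Q^{\mathrm{gp}}$. Analytic units have roots of all orders, so we can absorb them into the monomials $\chi^q$, $q\in Q$. We may then assume that $t_j=\chi^{p_j}$ for $j\le s$, and that the remaining $t_j$ are among the coordinates of $\C^l$.

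Let $N$ bound the order of the torsion subgroup of $Q^{\mathrm{gp}}/\langle p_1,\dots,p_s\rangle$. This group depends only on $\Sigma$, so one value of $N$ serves for all $y$ and $t$.

Let $u$ be a local parameter of $C$ at $0$. For $j\le s$, the function $\gamma^*t_j$ is a unit times $u^{n_j}$, with $n_j>0$. Absorbing these units in the same way, we identify the fibre product locally with
\[\{\chi^{p_1}=u^{n_1},\dots,\chi^{p_s}=u^{n_s}\}\times\C^{l'}\ \subseteq\ \Spec\C[Q\oplus\mathbb N]\times\C^{l'},\]
where $\C^{l'}$ is the germ of $\Sigma\cap\cY_t$. Inside the torus, these equations define a diagonalisable group with character group
\[M=(Q^{\mathrm{gp}}\oplus\Z)/\langle(p_j,-n_j)\mid j\le s\rangle.\]
Since the $p_j$ are independent, there is an exact sequence
\[0\to\Z\to M\to Q^{\mathrm{gp}}/\langle p_1,\dots,p_s\rangle\to 0.\]
So the torsion subgroup of $M$ has order $\le N$, whatever the $n_j$ are. The diagonalisable group is thus a union of at most $N$ translates of a subtorus. The normalisation of the closure of each translate is an affine toric variety, finite over $\Spec\C[Q\oplus\mathbb N]$. Its fibre over the origin is finite and torus-invariant, so it is either empty or the torus-fixed point.

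It follows that $Y'$ is toroidal, and that it has at most $N$ points over $(y,0)$. At each of them, the stratum of $Y'$ is locally isomorphic to $\Sigma\cap\cY_t$. As $Y'\to\cY\times_{\bar T}C$ is finite, each stratum $W$ of $Y'$ over $0$ is a finite \'etale cover of degree $\le N$ of a component of some $\Sigma\cap\cY_t$.

The local branches of the boundary of $Y'$ are distinguished by the orders of vanishing of $u$ and of the elements of $Q$. These elements are Cartier divisors on a Zariski neighbourhood of $y$, because $\cY$ has no self-intersection. So distinct local branches lie on distinct components, and $Y'$ has no self-intersection either.

Let $Y\to Y'$ be a projective toroidal resolution \cite[Chapter~II, \S2]{KKMS}. Each stratum of $Y$ is birational to the product of a stratum of $Y'$ with a torus. The components of the $D_J$ are closures of strata over $0$, so they have the required form.
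\end{proof}

\begin{proposition}\label{Prop:Limits}
Let $\cV\to T$ be a projective family of $n$-dimensional varieties over a variety of dimension $m$. After replacing $T$ with a dense open subset, there is an $(m-1)$-bounded set $\cB'$ with the following property: every limit of $\{\cV_t\}_{t\in T}$ is birational to some $\cV_t$ or to a member of $\cB'$.
\end{proposition}

\begin{proof}
Resolving the generic fibre and shrinking $T$, we may assume that $\cV\to T$ is smooth. Compactify it and apply Theorem~\ref{Thm:AK}. After shrinking $T$ again, it is an open subset of $\bar T$ as in Lemma~\ref{Lem:Strata}, and $\cY$ and $\cV$ are fibrewise birational over $T$.

Let $\cB'$ consist of the $n$-dimensional products $W\times\p^k$, with $W$ as in Lemma~\ref{Lem:Strata} and $t\in\bar T\setminus T$. We check that $\cB'$ is $(m-1)$-bounded. Stratify $\bar T\setminus T$ so that the varieties $\Sigma\cap\cY_t$ form topologically locally trivial families. A variety has finitely many \'etale covers of degree $\le N$, since its fundamental group is finitely generated. The covers of the geometric generic fibre over a stratum spread out over a finite cover of a dense open subset, and there they give all the covers of the closed fibres. Noetherian induction now proves the claim, as $\dim(\bar T\setminus T)\le m-1$.

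Let $\cX\to(C,0)$ be a smooth projective family in which uncountably many fibres are birational to fibres of $\cV$. The graphs of birational maps $\cX_c\rat\cV_t$ are parametrised by countably many varieties over $C\times T$, and one of these dominates $C$. Choose a curve in it that dominates $C$. After a finite base change, which does not alter $\cX_0$, and after shrinking $C$ around $0$, we get a morphism $\gamma\colon C\to\bar T$. It satisfies $\gamma(C\setminus\{0\})\subseteq T$, and the generic fibres of $\cX$ and $\gamma^*\cV$ are birational over $\C(C)$.

If $\gamma(0)\in T$, both families are smooth, and Theorem~\ref{Thm:KT} shows that $\cX_0$ is birational to $\cV_{\gamma(0)}$. Otherwise, take $Y$ from Lemma~\ref{Lem:Strata}. Theorem~\ref{Thm:KT}, applied to $\cX$ and to $Y$, gives
\[[\cX_0]=\sum_{\emptyset\ne J\subseteq I}(-1)^{|J|-1}\,[D_J\times\p^{|J|-1}].\]
This is an equality in a free abelian group. So $\cX_0$ is birational to a component of some $D_J\times\p^{|J|-1}$, hence to a member of $\cB'$.
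\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainSpec}]
After stratifying the base and taking finite covers, any $m$-bounded set is contained, up to birational equivalence, in the set of fibres of a family of varieties over a base of dimension $\le m$. So it suffices to prove the second assertion. This assertion also implies that every $m$-bounded set lies in a closed $m$-bounded set.

We use induction on $m$, starting with the empty set for $m=-1$. Choose disjoint dense open subsets $T_1,\dots,T_k$ of the $m$-dimensional components of the base, and sets $\cB'_1,\dots,\cB'_k$, as in Proposition~\ref{Prop:Limits}. The $\cB'_i$, together with the fibres over the complement of the $T_i$, form an $(m-1)$-bounded set. By induction, it lies in a closed $(m-1)$-bounded set $\cC$.

Consider a smooth projective family over a curve, with uncountably many fibres birational to members of $\cB\cup\cC$. Either uncountably many are birational to members of $\cC$, or uncountably many are birational to fibres over a single $T_i$. In the first case, all fibres are birational to members of $\cC$. In the second, they are all birational to members of $\cB\cup\cB'_i$. Hence $\cB\cup\cC$ is closed.
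\end{proof}

Corollary~\ref{Cor:Fano} follows from Theorems~\ref{MainSpec} and~\ref{Thm:BAB}\eqref{BAB1}.

\begin{thebibliography}{KKMS73}

\bibitem[AK00]{AK} D.~Abramovich and K.~Karu, \emph{Weak semistable reduction in characteristic $0$}, Invent. Math. \textbf{139} (2000), 241--273.

\bibitem[BCDP22]{BCDP} J.~Blanc, I.~Cheltsov, A.~Duncan and Yu.~Prokhorov, \emph{Birational self-maps of threefolds of (un)-bounded genus or gonality}, Amer. J. Math. \textbf{144} (2022); arXiv:1905.00940.

\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BDPP13]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

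\bibitem[Bir21]{Birkar} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021), 347--405.

\bibitem[BL20]{BL} C.~Birkar and K.~Loginov, \emph{Bounding non-rationality of divisors on 3-fold Fano fibrations}, arXiv:2007.15754.

\bibitem[BLZ21]{BLZ} J.~Blanc, S.~Lamy and S.~Zimmermann, \emph{Quotients of higher-dimensional Cremona groups}, Acta Math. \textbf{226} (2021), 211--318.

\bibitem[BQ24]{BQ} C.~Birkar and S.~Qu, \emph{Irrationality of degenerations of Fano varieties}, preprint, 2024.

\bibitem[BSY22]{BSY} J.~Blanc, J.~Schneider and E.~Yasinsky, \emph{Birational maps of Severi--Brauer surfaces, with applications to Cremona groups of higher rank}, preprint, 2022.

\bibitem[Flo26]{Floris} E.~Floris, \emph{Remarks on the group of birational selfmaps of a conic fibration}, arXiv:2602.12946.

\bibitem[Fru73]{Frumkin} M.~A.~Frumkin, \emph{A filtration in the three-dimensional Cremona group}, Mat. Sb. \textbf{90} (1973), 196--213.

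\bibitem[HM13]{HM} C.~Hacon and J.~McKernan, \emph{The Sarkisov program}, J. Algebraic Geom. \textbf{22} (2013), 389--405.

\bibitem[Isk96]{Isk} V.~A.~Iskovskikh, \emph{Factorization of birational maps of rational surfaces from the viewpoint of Mori theory}, Russian Math. Surveys \textbf{51} (1996), 585--652.

\bibitem[KKMS73]{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[Kol02]{Kollar} J.~Koll\'ar, \emph{Unirationality of cubic hypersurfaces}, J. Inst. Math. Jussieu \textbf{1} (2002), 467--476.

\bibitem[KT19]{KT} M.~Kontsevich and Yu.~Tschinkel, \emph{Specialization of birational types}, Invent. Math. \textbf{217} (2019), 415--432.

\bibitem[Lam14]{Lamy} S.~Lamy, \emph{On the genus of birational maps between threefolds}, in: Automorphisms in birational and affine geometry, Springer, 2014, 141--147.

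\bibitem[LS25]{LS} H.-Y.~Lin and E.~Shinder, \emph{Unboundedness for motivic invariants of birational automorphisms}, arXiv:2510.00290.

\bibitem[Man86]{Manin} Yu.~I.~Manin, \emph{Cubic forms}, 2nd ed., North-Holland, 1986.

\bibitem[Nak04]{Nakayama} N.~Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.

\bibitem[NS19]{NS} J.~Nicaise and E.~Shinder, \emph{The motivic nearby fiber and degeneration of stable rationality}, Invent. Math. \textbf{217} (2019), 377--413.

\end{thebibliography}
\end{document}
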